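\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Fam}{\mathfrak F}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ch}{ch}

\title{Matsusaka's big theorem for real polarizations}
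\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Matsusaka's big theorem to polarizations with real coefficients. More precisely, in every dimension, the non-uniruled smooth projective varieties with a given N\'eron--Severi lattice, Hilbert polynomial and real ample class form a bounded family. The same holds for uniruled varieties once the degrees of their covering rational curves are bounded from below. We deduce that a closed symplectic manifold carries only finitely many deformation types of K\"ahler structures with $h^{2,0}=0$, whether or not the symplectic class is rational.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Matsusaka's big theorem \cite{Mat72} is the basic finiteness result in the moduli theory of polarized varieties. It says that the smooth complex projective varieties carrying an ample line bundle with a given Hilbert polynomial form a bounded family. It was refined in \cite{KM83} and made effective in \cite{Siu93, Dem96}, and Birkar has proved far-reaching birational versions of it \cite{Bir23}.

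Much less is known when the polarization is a real cohomology class. This is the setting of the moduli spaces of Fujiki and Schumacher \cite{Fuj84, Sch84}, and it is unavoidable if one studies the K\"ahler structures on a fixed symplectic manifold. The classical proofs apply Riemann--Roch and vanishing theorems to multiples of the polarization, and these are no longer line bundles. One can approximate the polarization by a rational ample class, but the denominator that is needed depends on the variety. The results of \cite{Bir23} allow real coefficients, but they start from effective divisors whose coefficients are bounded from below, and producing such divisors is part of the problem. Our first main result is the following.

\begin{theorem}\label{t-symp}
Let $(M,\omega)$ be a closed connected symplectic manifold. Consider the complex structures $J$ on $M$ for which $\omega$ is a K\"ahler form and $h^{2,0}(M,J)=0$. The projective manifolds $(M,J)$ form a bounded family, and in particular they belong to finitely many deformation types. Moreover, some neighborhood of $[\omega]$ in $H^2(M,\R)$ lies in the K\"ahler cone of every such $J$.
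\end{theorem}

When $[\omega]$ is rational, the boundedness is Matsusaka's theorem. For surfaces, and for hyperk\"ahler manifolds, the underlying smooth manifold already allows only finitely many deformation types \cite{FrM94, Huy03}, but this fails in general \cite{ST16}. Note that $h^{2,0}$ depends only on $(M,\omega)$: if $\dim_\R M=2n\geq 4$, then the form $x\mapsto x^2\cdot[\omega]^{n-2}$ has $2h^{2,0}+1$ positive eigenvalues.

Theorem \ref{t-symp} follows from a purely algebraic statement.

\begin{definition}\label{d-type}
A \emph{numerical type} is a triple $(\Lambda,P,a)$, where $\Lambda$ is a free abelian group of finite rank, $P$ is a polynomial function on $\Lambda$, and $a\in\Lambda_\R$. A \emph{variety of type $(\Lambda,P,a)$} is a smooth complex projective variety $X$, together with an identification of $\Lambda$ with the group of line bundles on $X$ modulo numerical equivalence, such that $a$ is ample and $\chi(X,L)=P([L])$ for every line bundle $L$.
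\end{definition}

\begin{theorem}\label{t-main}
Fix a numerical type $(\Lambda,P,a)$ and a real number $\ve>0$. Let $\Fam$ be the class of varieties $X$ of this type such that $a\cdot C\geq\ve$ for every rational curve $C$ through a very general point of $X$. Then $\Fam$ is bounded, and some neighborhood of $a$ in $\Lambda_\R$ lies in the ample cone of every $X\in\Fam$.
\end{theorem}

\begin{corollary}\label{c-main}
The non-uniruled varieties of a given numerical type form a bounded family.
\end{corollary}

For rational $a$ the condition on rational curves is automatic, and the boundedness is again due to Matsusaka. In general the condition is necessary for the conclusion of Theorem \ref{t-main}. We do not know whether it follows from the numerical type alone; in Theorem \ref{t-symp} it is supplied by Gromov--Witten theory. We also make no claim about K\"ahler classes outside the real span of the divisor classes.

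There are two main difficulties. The first is to find any effective divisor of bounded degree, since a priori even the pseudo-effective cones could shrink to the ray $\R_{\geq0}a$. We bound these cones from below in terms of the Hodge index form, using an equation of Monge--Amp\`ere type solved by Fang and Ma \cite{FM24} and Bogomolov's inequality. The second difficulty is to pass from birational boundedness to boundedness, since small modifications along subvarieties of tiny volume are invisible to estimates. Here we use that all members of $\Fam$ have exactly the same volume $a^n$. This equality forces the sections of certain adjoint bundles to extend from one member to a family of birational models, and these sections then embed infinitely many other members.

The paper is laid out as follows. Section 2 contains the results that we quote and some lemmas. In Section 3 we find a neighborhood of $a$ which is big on every member of $\Fam$. In Section 4 we show that $\Fam$ is dominated, in codimension one, by a bounded family. The extension argument occupies Section 5, and the main theorems are proved in Section 6.

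\section{Preliminaries}

We work over $\mathbb C$. Varieties are irreducible and reduced, and $n\geq2$ denotes the dimension; for curves the main theorems are trivial. A class of projective varieties is \emph{bounded} if its members occur among the fibers of one projective morphism of schemes of finite type. We write $B\preceq B'$ if $B'-B$ is pseudo-effective. For singularities of pairs and the negativity lemma we refer to \cite{KM98}, and for volumes and multiplier ideals to \cite{Laz04}.

Let $\psi:Y\dashrightarrow X$ be a birational map of smooth projective varieties, and let $p:W\to Y$ and $q:W\to X$ be a common resolution. We put $\psi^*D=p_*q^*D$. We call $\psi$ a \emph{birational contraction} if $\psi^{-1}$ contracts no divisor. In this case
\begin{equation}\label{e-sections}
H^0(Y,kK_Y+\psi^*D)=H^0(X,kK_X+D)
\end{equation}
as spaces of rational $k$-canonical forms, for every divisor $D$ and every $k\geq0$. Indeed, a section on $X$ pulls back to $W$ and pushes forward to $Y$, and the converse holds because every prime divisor of $X$ appears on $Y$.

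\subsection{Volumes}

\begin{theorem}[{\cite[Theorems A and B]{BFJ09}}]\label{t-bfj}
On a smooth projective variety the volume is of class $\mathcal C^1$ on the big cone. Let $D$ be a prime divisor. The derivative of $\vol$ at $B$ in the direction $D$ equals $nB^{n-1}\cdot D$ if $B$ is nef and big. If $B$ is big and rational, then it equals $n\vol_{X|D}(B)$, and so it is at most $n\vol(B|_D)$.
\end{theorem}

\begin{lemma}\label{l-threshold}
Let $A$ be an ample $\R$-divisor and $D$ a prime divisor on a smooth projective variety. Put $v=A^n$ and $d=D\cdot A^{n-1}$. If $-D^2\cdot A^{n-2}\leq\lambda d^2$ with $\lambda>0$, then
\[
D\preceq \frac{\lambda d}{(1+\lambda v)^{1/n}-1}\,A.
\]
\end{lemma}

\begin{proof}
Fujita approximation and the Khovanskii--Teissier inequalities on $D$ give
\[
\vol(B|_D)\leq \max(0,B\cdot A^{n-2}\cdot D)^{n-1}/d^{\,n-2}.
\]
By Theorem \ref{t-bfj} and continuity, $n$ times the right hand side bounds the derivative of $\vol$ in the direction $D$ at every big class $B$. Let $\tau=\sup\{u: A-uD\text{ is big}\}$. Then
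\[
v\leq n\int_0^\tau d\,(1+\lambda ud)^{n-1}\,\mathrm du=\frac{(1+\lambda\tau d)^n-1}{\lambda}.
\]
Since $\tau D\preceq A$, the lemma follows.
\end{proof}

The next lemma is a special case of a theorem of Jiao \cite{Jia25}. We include a proof, which follows the approach to Fujita approximation in \cite{DEL00}.

\begin{lemma}\label{l-usc}
Let $f:\mathcal Y\to S$ be a smooth projective morphism of smooth varieties with connected fibers $Y_s$, and let $L$ be a divisor on $\mathcal Y$. If $\vol(L_s)\geq w>0$ for a Zariski dense set of points $s$, then $\vol(L_s)\geq w$ for very general $s$.
\end{lemma}

\begin{proof}
Let $H$ be $f$-very ample and $B=K_{\mathcal Y/S}+(n+1)H$, so that each $B_s$ is base point free. Fix $m>0$. Over a dense open subset $S_m$, the direct image of $mL+B$ commutes with base change, and a principalization of the relative base ideal restricts to a principalization on each fiber. Thus the free part $M_s$ of $|mL_s+B_s|$ has the same top self-intersection for all $s\in S_m$.

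Pick $s\in S_m$ with $\vol(L_s)\geq w$, and put $\mathcal J=\mathcal J(\|mL_s\|)$. Let $\mu:Y'\to Y_s$ be a resolution on which $M_s$ is free and $\mathcal J\cdot\OO_{Y'}=\OO_{Y'}(-F)$. The sheaf $\mathcal J\otimes\OO(mL_s+B_s)$ is globally generated \cite[Corollary 11.2.13]{Laz04}, so $m\mu^*L_s-F\preceq M_s$. By subadditivity, all sections of $kmL_s$ vanish along $\mathcal J^k$. Therefore
\[
M_s^n\geq\vol(m\mu^*L_s-F)=m^n\vol(L_s)\geq m^nw.
\]
It follows that $\vol(L_s+B_s/m)\geq w$ for all $s\in S_m$. For $s\in\bigcap_m S_m$ we let $m\to\infty$.
\end{proof}

\subsection{Rational curves}

\begin{theorem}[{\cite{Miy87}, \cite[Theorem 9.0.2]{SB92}}]\label{t-miy}
Let $X$ be a smooth projective variety and $A$ an ample $\Q$-divisor. Suppose that the maximal destabilizing subsheaf $\mathcal T\subset T_X$ has $c_1(\mathcal T)\cdot A^{n-1}>0$. Then through a general point of $X$ there is a rational curve $C$ with
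\[
A\cdot C\leq \frac{2nA^n}{c_1(\mathcal T)\cdot A^{n-1}}.
\]
\end{theorem}

The following is what Koll\'ar and Ruan prove in order to show that uniruledness is a symplectic invariant.

\begin{theorem}[{\cite[Theorem 4.2.10]{Kol98}, \cite[Proposition 4.9]{Rua99}}]\label{t-gw}
Let $X$ be a uniruled smooth projective variety and $H$ a very ample divisor. Let $C$ have the least $H$-degree among the rational curves through a very general point. Then some genus zero Gromov--Witten invariant of $X$ in the class $[C]$ is non-zero.
\end{theorem}

\subsection{Analytic results}

\begin{theorem}[{\cite{WN19}, see also \cite{Tom10}}]\label{t-wn}
Let $X$ be a smooth projective variety. The dual of the pseudo-effective cone $\mathcal E\subset H^{1,1}(X,\R)$ is the closure of the set of classes of smooth, closed, strictly positive $(n-1,n-1)$-forms.
\end{theorem}

Recall that the intersection of $\mathcal E$ with the real N\'eron--Severi space is the closure of the cone of effective $\R$-divisors.

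Fang and Ma extended the numerical criteria of Chen \cite{Che21} and Datar--Pingali \cite{DP21} to equations whose coefficients are closed positive forms. We need the case in which these forms have bidegrees $(n-1,n-1)$ and $(n,n)$. The numerical condition is then automatic on subvarieties of codimension at least two.

\begin{theorem}[\cite{FM24}]\label{t-fm}
Let $X$ be a connected compact K\"ahler manifold and $A$ a K\"ahler class. Let $\Omega$ be a smooth, closed, strictly positive $(n-1,n-1)$-form and $\Phi$ a smooth positive volume form. Assume that $A^n=[\Omega]\cdot A+\int_X\Phi$, and that $nA^{n-1}\cdot D>[\Omega]\cdot D$ for every prime divisor $D$. Then there is a K\"ahler form $\omega\in A$ with
\[
\omega^n=\Omega\wedge\omega+\Phi.
\]
\end{theorem}

We use the Ohsawa--Takegoshi theorem in the following form.

\begin{theorem}[{\cite{OT87}, \cite[Theorem 3.1]{Siu02}}]\label{t-ot}
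Let $\mathcal Y$ be a smooth projective family over a disc, with central fiber $Y_0$. Let $L$ be a line bundle on $\mathcal Y$ with a singular metric whose local weights $\varphi$ are plurisubharmonic and not identically $-\infty$ on $Y_0$. Then every $\sigma\in H^0(Y_0,K_{Y_0}+L)$ with $\int_{Y_0}|\sigma|^2e^{-\varphi}<\infty$ extends to a section of $K_{\mathcal Y}+L$.
\end{theorem}

\subsection{Birational boundedness}

\begin{theorem}[{\cite[Theorem 1.1]{Bir23}}]\label{t-birkar}
Given $n$ and $\epsilon,\delta>0$, there is an integer $m>0$ with the following property. Let $Z$ be an $\epsilon$-lc projective variety of dimension $n$, and let $N$ be a nef and big $\R$-divisor with $K_Z\preceq N$. Assume that $N=E+R$, where $E$ is integral and pseudo-effective, and $R\geq0$ has all its non-zero coefficients at least $\delta$. Then $|\lfloor mN\rfloor|$ defines a birational map.
\end{theorem}

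We need a variant in which the integral divisor is not nef.

\begin{lemma}\label{l-birational}
There is an integer $m>0$, depending only on $n$, with the following property. Let $X$ be a smooth projective variety, $L$ a divisor and $A$ an ample $\R$-divisor. If $K_X+A$ and $L-A$ are big, then $|m(K_X+L)|$ defines a birational map.
\end{lemma}

\begin{proof}
After perturbing $A$ we may assume that $L=A+\Delta$ for a $\Q$-divisor $\Delta\geq0$. If $V$ is a birational model of $X$, then $A_V$ denotes the divisor obtained by pulling $A$ back to a common resolution and pushing it forward to $V$.

Let $p:W\to X$ be a log resolution of $\Delta$, and put
\[
L_W=p^*L-\lfloor p^*\Delta\rfloor=A_W+\{p^*\Delta\}.
\]
Then $L_W$ is $\Q$-linearly equivalent to a big klt boundary, and $K_W+L_W$ is big. By \cite{BCHM10} it has a $\Q$-factorial log terminal model $W\dashrightarrow Z$. The push-forward $N$ of $K_W+L_W$ is a nef and big integral divisor, and $N\geq K_Z+A_Z$. The sections of multiples of $N$ give sections of the same multiples of $K_W+L_W$, and hence of $K_X+L$. So it suffices to show that a bounded multiple of $N$ defines a birational map.

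By \cite[Corollary 1.4.3]{BCHM10}, there is a $\Q$-factorial model $\pi:Z'\to Z$ which extracts exactly the divisors of log discrepancy less than $1/2$ with respect to $(Z,0)$. Let $\Sigma$ be their sum. Then $Z'$ is $\frac12$-lc, and $\pi^*K_Z=K_{Z'}+B$ with $B\geq\frac12\Sigma$. Since $A$ is nef, the negativity lemma gives $A_{Z'}\leq\pi^*A_Z$. Hence
\[
\pi^*N-\tfrac12\Sigma\geq K_{Z'}+A_{Z'}.
\]
The right hand side is big, because $X$ is smooth and $K_X+A$ is big. Thus the integral divisor $E=\lfloor4\pi^*N\rfloor-\Sigma\geq 4\pi^*N-2\Sigma$ is big. The non-zero coefficients of $4\pi^*N-E$ are at least $1$. Finally, $4\pi^*N-K_{Z'}\geq3\pi^*N+\pi^*A_Z$ is big. So Theorem \ref{t-birkar} applies to $4\pi^*N$.
\end{proof}

\begin{lemma}\label{l-resolution}
Given $n$ and $d$, there is a number $C$ with the following property. Every $n$-dimensional subvariety $Z\subset\PP^N$ of degree at most $d$ has a resolution $g:Y\to Z$ with a very ample divisor $H$ such that $H\preceq Cg^*\OO_Z(1)$ and $K_Y\preceq CH$.
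\end{lemma}

\begin{proof}
The linear span of $Z$ has dimension less than $n+d$, so these varieties lie in finitely many families. Resolve the generic fiber of one of them. The pull-back of $\OO(1)$ is big, so for any very ample $H$ and any sufficiently large integer $C$, both $Cg^*\OO(1)-H$ and $CH-K_Y$ have sections. These data spread out over a dense open subset of the base, and we conclude by Noetherian induction.
\end{proof}

\section{Uniform bigness}

We start with two estimates that hold on any smooth projective variety. The first is an infinitesimal counterpart of the stability of the Brunn--Minkowski inequality \cite{FMP09}. The idea of adapting the K\"ahler form to a test form by a Monge--Amp\`ere equation is familiar from the work on transcendental Morse inequalities, see \cite{Pop16}.

\begin{proposition}\label{p-hodge}
Let $X$ be a smooth projective variety, $A$ an ample $\R$-divisor, and $\delta$ an $\R$-divisor with $\delta\cdot A^{n-1}=0$. Then there is a pseudo-effective $\R$-divisor $B$ such that $\delta+B$ is pseudo-effective and
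\[
B\cdot A^{n-1}\leq 2n\sqrt{A^n}\sqrt{-\delta^2\cdot A^{n-2}}.
\]
\end{proposition}

\begin{proof}
Let $r$ be the right hand side. We may assume that $\delta\not\equiv0$, so that $r>0$. Let $\Sigma$ be the compact convex set of pseudo-effective divisor classes $B$ with $B\cdot A^{n-1}\leq r$. Suppose that $\delta+\Sigma$ does not meet $\mathcal E$. Then some class $\gamma$ in the dual cone of $\mathcal E$ is negative on $\delta+\Sigma$. By Theorem \ref{t-wn} we may assume that $\gamma=[\Omega]$, where $\Omega$ is smooth, closed and strictly positive. Rescale $\Omega$ so that the maximum of $\gamma$ on $\Sigma$ is $r/2$. Then
\[
\gamma\cdot\delta<-r/2,\qquad\text{and}\qquad\gamma\cdot B\leq\tfrac12B\cdot A^{n-1}
\]
for every pseudo-effective $\R$-divisor $B$. In particular $\gamma\cdot A<A^n$, and Theorem \ref{t-fm} applies to any positive volume form $\Phi$ of mass $A^n-\gamma\cdot A$. It gives a K\"ahler form $\omega\in A$ with $\Omega\wedge\omega\leq\omega^n$.

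Let $\theta$ be the $\omega$-harmonic representative of $\delta$, and let $|\theta|^2$ be the sum of the squares of its eigenvalues with respect to $\omega$. Since $\theta\wedge\omega^{n-1}=0$, we have $|\theta|^2\omega^n=-n(n-1)\,\theta^2\wedge\omega^{n-2}$. We also have $-\theta\leq|\theta|\omega$. By the Cauchy--Schwarz inequality,
\[
\frac r2<-\int_X\theta\wedge\Omega\leq\int_X|\theta|\,\omega\wedge\Omega\leq\int_X|\theta|\,\omega^n
\leq\sqrt{A^n}\sqrt{-n(n-1)\,\delta^2\cdot A^{n-2}}\leq\frac r2.
\]
This is a contradiction.
\end{proof}

The second estimate limits the negativity of prime divisors. It uses Bogomolov's inequality for unstable sheaves in the manner of \cite{Lan04}, and it is the only place where the hypothesis on rational curves is needed.

\begin{lemma}\label{l-negativity}
Let $X$ be a smooth projective variety and $A$ an ample $\R$-divisor. Assume that $A\cdot C\geq\ve>0$ for every rational curve $C$ through a very general point, and put $\mu=2nA^n/\ve$. Then every prime divisor $D$ satisfies
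\[
-D^2\cdot A^{n-2}\leq(2c_2(X)-K_X^2)\cdot A^{n-2}+\frac n{A^n}\Bigl(n\mu+\bigl|(K_X+D)\cdot A^{n-1}\bigr|\Bigr)^2.
\]
\end{lemma}

\begin{proof}
Adding a small ample class to $A$ preserves the hypothesis, so by continuity we may assume that $A$ is rational. By Theorem \ref{t-miy}, every non-zero subsheaf of $T_X$ has slope at most $\mu$. Differentiating local equations of $D$ gives an exact sequence
\[
0\to\mathcal V\to T_X\to\OO_D(D)\to\mathcal Q\to0,
\]
where $\mathcal Q$ is supported on the singular locus of $D$. Thus $c_1(\mathcal V)=-(K_X+D)$. Since $\ch_2(\mathcal Q)$ is the class of an effective cycle,
\begin{equation}\label{e-ch}
2\ch_2(\mathcal V)\cdot A^{n-2}\geq(K_X^2-2c_2(X)-D^2)\cdot A^{n-2}.
\end{equation}

Let $\mathcal V_j$ be the Harder--Narasimhan factors of $\mathcal V$, with ranks $r_j$ and slopes $\mu_j$. We have $\mu_j\leq\mu$ and $\sum r_j\mu_j=-(K_X+D)\cdot A^{n-1}$. Hence $|\mu_j|\leq n\mu+|(K_X+D)\cdot A^{n-1}|$. Bogomolov's inequality \cite[Theorem 7.3.1]{HL10} and the Hodge index theorem give
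\[
2\ch_2(\mathcal V_j)\cdot A^{n-2}\leq\frac{c_1(\mathcal V_j)^2\cdot A^{n-2}}{r_j}\leq\frac{r_j\mu_j^2}{A^n}.
\]
Now sum over $j$ and compare with \eqref{e-ch}.
\end{proof}

\begin{notation}\label{n-fixed}
Until the end of Section 5 we fix $(\Lambda,P,a)$, $\ve$ and $\Fam\neq\emptyset$ as in Theorem \ref{t-main}. A \emph{constant} is a positive number depending only on these data. Let $\rho$ be the rank of $\Lambda$. For $X\in\Fam$ we write $A$ for an $\R$-divisor of class $a$, and $\deg B=B\cdot A^{n-1}$.

By Riemann--Roch, $P$ determines $n$ and the functions $x^n$, $K_X\cdot x^{n-1}$ and $(K_X^2+c_2(X))\cdot x^{n-2}$ on $\Lambda_\R$. Put $v=a^n$. By the Hodge index theorem the pairing $x\cdot y\cdot a^{n-2}$ is non-degenerate, and
\[
\|x\|^2=\frac2v(x\cdot a^{n-1})^2-x^2\cdot a^{n-2}
\]
defines a Euclidean norm on $\Lambda_\R$. It follows that the class $K\in\Lambda$ of $K_X$ and the number $c_2(X)\cdot A^{n-2}$ do not depend on $X$.
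\end{notation}

\begin{theorem}\label{t-big}
There are constants $c_0$ and $C_0$ such that the following hold for every $X\in\Fam$.
\begin{enumerate}
\item Every prime divisor $D$ on $X$ has $\deg D\geq c_0$.
\item For every $x\in\Lambda_\R$, the class $x+C_0\|x\|a$ is pseudo-effective on $X$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{l-negativity} there is a constant $C_1$ such that $\|D\|\leq C_1(1+\deg D)$ for every prime divisor $D$. So the classes of the prime divisors of degree at most $1$ lie in a finite subset of $\Lambda$ which is independent of $X$. Their degrees are positive, and this proves (1).

It follows that $-D^2\cdot A^{n-2}\leq\|D\|^2\leq\lambda(\deg D)^2$ for a constant $\lambda$. By Lemma \ref{l-threshold}, there is a constant $C_2$ with $D\preceq C_2(\deg D)A$. Taking sums and limits, we obtain $B\preceq C_2(\deg B)A$ for every pseudo-effective $B$. If $\deg x=0$, then Proposition \ref{p-hodge} now shows that $x+2nC_2\sqrt v\,\|x\|a$ is pseudo-effective. In general $x$ is the orthogonal sum of such a class and a multiple of $a$, and (2) follows.
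\end{proof}

\begin{corollary}\label{c-divisors}
There is a basis $d_1,\dots,d_\rho\in\Lambda$ of $\Lambda_\R$ such that $a=\sum a_jd_j$ with all $a_j>0$, and such that every $X\in\Fam$ carries effective divisors $D_j$ of class $d_j$ for which $|D_j|$ defines a birational map.
\end{corollary}

\begin{proof}
By Theorem \ref{t-big} there is an open convex cone $\mathcal U\ni a$ whose elements are big on every $X\in\Fam$. Choose $\tau>0$ with $K+\tau a\in\mathcal U$. Choose a basis $u_1,\dots,u_\rho\in\Lambda\cap\mathcal U$ of $\Lambda_\R$ in which $a$ has positive coordinates. Replacing the $u_j$ by multiples, we may assume that $u_j-K-\tau a\in\mathcal U$. Apply Lemma \ref{l-birational} to $\tau A$ and a divisor $L$ of class $u_j-K$, and put $d_j=mu_j$.
\end{proof}

From now on we fix such divisors $D_1,\dots,D_\rho$ on each $X\in\Fam$.

\section{Boundedness in codimension one}

Corollary \ref{c-divisors} shows that $\Fam$ is birationally bounded. In this section we improve the bounded models until they contain every prime divisor of $X$.

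\begin{definition}
A \emph{$C$-model} of $X\in\Fam$ is a birational map $\psi:Y\dashrightarrow X$ from a smooth projective variety, together with a very ample divisor $H$ on $Y$, such that $K_Y\preceq CH$ and $p^*H\preceq Cq^*A$. Here $p:W\to Y$ and $q:W\to X$ form a common resolution.
\end{definition}

On a $C$-model we have $(p^*H)^l\cdot(q^*A)^{n-l}\leq C^lv$ for all $l$. By Theorem \ref{t-big},
\begin{equation}\label{e-degrees}
H^n\leq C^nv\qquad\text{and}\qquad \psi^*B\cdot H^{n-1}\leq C_0\|B\|\,C^{n-1}v
\end{equation}
for every $\R$-divisor $B$ on $X$.

\begin{theorem}\label{t-codim}
There is a constant $C$ such that every $X\in\Fam$ has a $C$-model $\psi:Y\dashrightarrow X$ which is a birational contraction.
\end{theorem}

\begin{proof}
Since $D_1\preceq C_0\|d_1\|A$, the image of $X$ under $|D_1|$ has bounded degree. Lemma \ref{l-resolution} turns it into a $C$-model for some constant $C$.

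Let $(Y,H)$ be any $C$-model. We identify a prime divisor $E$ of $X$ with its strict transform on $W$, and put
\[
k_E(Y)=\mult_EK_{W/Y},\qquad k(Y)=\sum_{E\subset X}k_E(Y).
\]
These are non-negative integers, and $\psi$ is a birational contraction if and only if $k(Y)=0$. The divisor $K_Y+(n+1)H$ is nef, so $K_{W/Y}\preceq K_W+(n+1)p^*H$. Intersecting with $(q^*A)^{n-1}$ and using Theorem \ref{t-big}, we get
\begin{equation}\label{e-k}
c_0\,k(Y)\leq K\cdot a^{n-1}+(n+1)Cv.
\end{equation}
So it is enough to apply the next claim a bounded number of times.

\begin{claim}\label{cl-improve}
If $k(Y)>0$, then there is a $C'$-model $Y'$ with $k(Y')<k(Y)$, where $C'$ depends only on $C$ and on the fixed data.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl-improve}]
In this proof, bounds are allowed to depend on $C$. Pick $E\subset X$ with $k_E(Y)>0$, so that $E$ is $p$-exceptional. For an $\R$-divisor $B$ on $X$, put
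\[
\ell(B)=\mult_E(p^*\psi^*B-q^*B).
\]
By the negativity lemma, $\ell$ depends only on the numerical class of $B$, and $F=p^*\psi^*A-q^*A$ is effective. A general point of $E$ lies on a curve in $E$ which is contracted by $p$ but not by $q$. Such a curve meets $F$ negatively. Hence $E$ is a component of $F$, that is, $\ell(a)>0$.

We next bound $\ell(a)$ from below. We have $0\leq\mult_ED_j\leq(\deg D_j)/c_0$. The effective divisor $\psi^*D_j$ has bounded degree by \eqref{e-degrees}, and hence bounded multiplicity at every point. Its log canonical threshold is therefore bounded from below. Since $k_E(Y)$ is bounded by \eqref{e-k}, so is $\mult_Ep^*\psi^*D_j$. Thus the integers $\ell(d_j)$ are bounded. So $\ell(a)=\sum a_j\ell(d_j)$ belongs to a finite set, and it is bounded away from zero.

Choose a bounded number $t$ with $t\ell(a)>k_E(Y)+1$. Let $B=\frac1NB'$, where $N\geq2$ and $B'$ is a general member of a very ample linear system, chosen so that $\|B-ta\|\leq1$ and $\ell(B)>k_E(Y)+1$. Since $B'$ is general, $\psi^*B'$ is reduced and $\mult_EB=0$. So the multiplier ideal $\mathfrak a=\mathcal J(Y,\psi^*B)$ has cosupport of codimension at least two, and
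\[
\ord_E\mathfrak a\geq\lfloor\ell(B)\rfloor-k_E(Y)>0.
\]

If $G$ is a prime divisor of degree $e$ on $Y$, then $eH-G$ is base point free. Indeed, for a given point $y$ and a general projection $\pi:Y\to\PP^n$, the effective divisor $\pi^*\pi_*G-G$ misses $y$. By \eqref{e-degrees}, there is therefore a bounded integer $l$ such that $(l-n)H-\psi^*B$ is ample. Nadel vanishing and Castelnuovo--Mumford regularity show that $\mathfrak a\otimes\OO_Y(K_Y+lH)$ is globally generated.

Hence the sections of $\mathfrak a\otimes\OO_Y(K_Y+(l+1)H)$ embed the blow up of $\mathfrak a$ in a projective space, and the hyperplane class is $\preceq$ the pull-back of $(C+l+1)H$. Lemma \ref{l-resolution} gives a $C'$-model $Y'$ with a morphism $Y'\to Y$ such that $\mathfrak a\cdot\OO_{Y'}=\OO_{Y'}(-F')$. The divisor $F'$ is exceptional over $Y$ and contains the center of $E$. Thus $\ord_EK_{Y'/Y}>0$. Since $k_{E'}(Y)=k_{E'}(Y')+\ord_{E'}K_{Y'/Y}$ for every prime divisor $E'$ of $X$, we obtain $k(Y')<k(Y)$.
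\end{proof}

This proves the theorem.
\end{proof}

\section{Towards uniform ampleness}

The following result is the heart of the paper.

\begin{theorem}\label{t-sequence}
For every sequence $X_1,X_2,\dots$ in $\Fam$, some element of $\Lambda$ is ample on $X_i$ for infinitely many $i$.
\end{theorem}

We first describe the argument. The models of Theorem \ref{t-codim} are dense in a family on which the class corresponding to $a$ has generic volume $v$. So almost all sections of a divisor close to a multiple of $A$ extend from $X_1$ to this family. The Ohsawa--Takegoshi theorem upgrades this to the extension of all sections of suitable very ample adjoint divisors. As in \cite{BCHM10}, these divisors are found by Diophantine approximation. Their sections deform $X_1$ inside a product of projective spaces, and comparing volumes identifies the deformations with the $X_i$. The principle that equality of volumes forces equality of models goes back to \cite{FKL16} and \cite[Chapter 5]{Kol23}.

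\begin{proof}[Proof of Theorem \ref{t-sequence}]
Use the basis $d_1,\dots,d_\rho$ to identify $\Lambda_\R$ with $\R^\rho$. For $x\in\R^\rho$ we write $D(x)=\sum x_jD_j$ on any of the $X_i$, and we take $A=D(a)$.

Let $\psi_i:Y_i\dashrightarrow X_i$ be given by Theorem \ref{t-codim}. By \eqref{e-degrees}, the varieties $Y_i$ and the effective divisors $\psi_i^*D_j$ have bounded degree. So there are a smooth projective morphism $f:\mathcal Y\to S$ with connected fibers over a scheme of finite type, relative effective Cartier divisors $G_1,\dots,G_\rho$ on $\mathcal Y$, and points $s_i\in S$, such that $Y_{s_i}=Y_i$ and $G_j|_{Y_i}=\psi_i^*D_j$. Put $G(x)=\sum x_jG_j$. We use the same symbol for its restrictions to fibers.

Replace $S$ by a reduced closed subscheme which is minimal among those containing $s_i$ for infinitely many $i$, and discard the other terms. Then $S$ is irreducible, and \emph{every dense open subset of $S$ contains $s_i$ for all but finitely many $i$}. After shrinking $S$ and renumbering, we may assume that $S$ is smooth.

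Fix $\eta>0$ such that $\eta\sum D_j$ has multiplicity less than $1/2$ at every point of $X_1$.

\begin{claim}\label{cl-extend}
Let $x\in\Z^\rho$, and suppose that $x-ta\in(0,\eta)^\rho$ for some $t>0$. Then $h^0(Y_s,K_{Y_s}+G(x))$ is constant in a neighborhood of $s_1$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl-extend}]
Choose a smooth affine curve $T$ and a morphism $T\to S$ which sends a point $0$ to $s_1$, and whose image meets the open set where this $h^0$ is minimal. It suffices to show that every section of $K_{Y_1}+G(x)$ extends to $\mathcal Y_T=\mathcal Y\times_ST$ over a disc around $0$.

Let $H'$ be very ample on $X_1$. Choose a rational number $0<\lambda<1/(2t)$ such that $A-\lambda H'$ is ample. Choose $b\in\Q^\rho$, with $b_j\geq a_j$ for all $j$, so close to $a$ that
\[
e:=x-tb\in(0,\eta)^\rho,\qquad D(b)-\lambda H'\text{ is ample on }X_1,\qquad D(b)^n<v+\lambda^n.
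\]
By \eqref{e-sections}, we have $\vol(Y_i,G(b))=\vol(X_i,D(b))\geq v$ for all $i$. Lemma \ref{l-usc} shows that $\vol(Y_s,G(b))\geq v$ for very general $s$.

Let $m$ be large and divisible, and let $U$ be the image of the restriction map
\[
H^0(\mathcal Y_T,mG(b))\to H^0(Y_1,mG(b))=H^0(X_1,mD(b)).
\]
Since $T$ is a smooth affine curve, $\dim U$ is the generic value of $h^0(mG(b))$ on the fibers over $T$. This is at least its generic value over $S$, so
\[
\dim U\geq v\,\frac{m^n}{n!}-o(m^n).
\]
On the other hand, $m(D(b)-\lambda H')$ is base point free, so $mD(b)$ separates $\lambda m$-jets at every point $z\in X_1$. The sections vanishing to order at least $\lambda m$ at $z$ thus form a space of dimension
\[
h^0(X_1,mD(b))-\binom{\lambda m+n-1}{n}=\bigl(D(b)^n-\lambda^n\bigr)\frac{m^n}{n!}+o(m^n).
\]
Fix $m$ so that this is less than $\dim U$. Then at every point of $X_1$, some element of $U$ vanishes to order less than $\lambda m$.

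Lift a basis of $U$ to sections $u_1,\dots,u_N$ on $\mathcal Y_T$, and let $g_j$ be the section defining $G_j$. Since $x=tb+e$, the weights
\[
\varphi=\frac tm\log\sum_l|u_l|^2+\sum_je_j\log|g_j|^2
\]
define a metric on $\OO(G(x))$ as in Theorem \ref{t-ot}. The same formula, with the equations of the $D_j$ in place of the $g_j$, defines a metric $\varphi'$ on $\OO_{X_1}(D(x))$. Normalize Lelong numbers so that $\log|z|^2$ has Lelong number $1$. Those of $\varphi'$ are less than $t\lambda+1/2<1$, so $e^{-\varphi'}$ is locally integrable by Skoda's theorem.

Let $\sigma\in H^0(Y_1,K_{Y_1}+G(x))=H^0(X_1,K_{X_1}+D(x))$. The volume forms $|\sigma|^2e^{-\varphi}$ and $|\sigma|^2e^{-\varphi'}$ agree on a common dense Zariski open subset of $Y_1$ and $X_1$. Hence the first one has finite integral, and $\sigma$ extends by Theorem \ref{t-ot}.
\end{proof}

We now choose the adjoint divisors. Fix $\tau>0$ with $\tau a\in(0,\eta)^\rho$, and $\theta>0$ such that the ball of radius $2\theta$ around $\tau a$ lies in $(0,\eta)^\rho$. Fix $t_0\gg0$. By Dirichlet's theorem, there are $y\in\Z^\rho$ and $t\geq t_0$ with $\|y-ta\|<\theta$, and $t$ can be taken arbitrarily large. The real span of these vectors $y$ is closed, so it contains $a$. Both $y$ and $2y$ satisfy the hypothesis of Claim \ref{cl-extend}, with $t-\tau$ and $2t-\tau$ in place of $t$. If $t_0$ is large, then $K_{X_1}+D(y)$ and $K_{X_1}+D(2y)$ are very ample.

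Writing $y=2y-y$, we obtain vectors $x_1,\dots,x_k\in\Z^\rho$ and real numbers $c_1,\dots,c_k$ such that Claim \ref{cl-extend} applies to each $x_l$, each $K_{X_1}+D(x_l)$ is very ample, and
\begin{equation}\label{e-combination}
\sum_lc_l=0,\qquad\sum_lc_lx_l=a.
\end{equation}

Put $N_l=K_{\mathcal Y/S}+G(x_l)$. By Claim \ref{cl-extend} and Grauert's theorem, after shrinking $S$ around $s_1$ the sheaves $f_*\OO(N_l)$ are free and commute with base change. Their bases define a rational map $\phi$ from $\mathcal Y$ to a product $\PP$ of $k$ projective spaces. It is defined at the generic point of every fiber. On $Y_1$ it is the composition of $\psi_1$ with a closed embedding $X_1\subset\PP$. Let $h_l$ be the hyperplane classes on $\PP$, and put
\[
h=\sum_lh_l,\qquad\alpha=\sum_lc_lh_l.
\]
By \eqref{e-combination}, $\alpha|_{X_1}\equiv A$.

Let $p:\mathcal W\to\mathcal Y$ be a resolution which principalizes the relative base ideals of the $N_l$, and let $r:\mathcal W\to\PP$ be the induced morphism. Then
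\begin{equation}\label{e-fixed}
K_{\mathcal W/S}+p^*G(x_l)\sim r^*h_l+F_l,\qquad F_l\geq K_{\mathcal W/\mathcal Y}.
\end{equation}
Put $F=\sum F_l$. Let $S^\circ\subset S$ be a dense open subset over which $\mathcal W$ is smooth, each $W_s\to Y_s$ is birational, and $F$ contains no fiber. It need not contain $s_1$.

\begin{claim}\label{cl-deform}
After shrinking $S^\circ$, the following hold for all $s\in S^\circ$: the class $\alpha$ is ample on $r(W_s)$, and
\[
(r^*\alpha)^n\cdot W_s=v,\qquad (r^*h)^{n-1}\cdot F\cdot W_s=0.
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{cl-deform}]
The intersection numbers are constant on $S^\circ$. The ampleness of $\alpha$ on the fibers of a closed subset of $\PP\times S$ is an open condition. Indeed, if $\alpha$ is ample on one fiber, then it is a convex combination of rational classes on $\PP$ which are ample on that fiber. So it suffices to find one point $s\in S^\circ$ with the stated properties.

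Choose a smooth curve $T$ and a morphism $T\to S$ which sends $0$ to $s_1$ and whose image meets $S^\circ$. Let $\mathcal Z\subset\PP\times T$ be the closure of the image of $\mathcal Y_T$. It is irreducible and flat over $T$, and $Z_0\supset X_1$. So its fibers have pure dimension $n$. Let $u\in T$ be very general, with image $s\in S^\circ$. Then $Z_u=r(W_s)$, and
\begin{align*}
h^n\cdot X_1\leq h^n\cdot Z_0=h^n\cdot Z_u&\leq\vol(W_s,r^*h)\leq\vol(W_s,r^*h+F)\\
&=\vol\Bigl(Y_s,\sum N_l\Bigr)\leq\vol\Bigl(Y_1,\sum N_l\Bigr)=h^n\cdot X_1.
\end{align*}
In the second line we have used \eqref{e-fixed}, the semicontinuity of $h^0$ over $T$, and \eqref{e-sections}.

Hence all these inequalities are equalities. The first shows that $Z_0=X_1$ as cycles. So $\alpha$ is ample on $Z_0$, and therefore on $Z_u$. The second shows that $W_s\to Z_u$ is birational, so that $(r^*\alpha)^n\cdot W_s=\alpha^n\cdot Z_0=v$. The third shows that the volume is constant on the segment from $r^*h$ to $r^*h+F$. By Theorem \ref{t-bfj}, this gives $(r^*h)^{n-1}\cdot F\cdot W_s=0$.
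\end{proof}

The open set $S^\circ$ contains $s_i$ for all but finitely many $i$, so the next claim completes the proof.

\begin{claim}\label{cl-identify}
If $s_i\in S^\circ$, then $kK_{X_i}+D(x_1+\dots+x_k)$ is ample on $X_i$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl-identify}]
Let $W\to W_{s_i}$ be a resolution which dominates $X_i$, with morphisms $p:W\to Y_i$ and $q:W\to X_i$. Let $r:W\to Z$ be the Stein factorization of $W\to\PP$. By Claim \ref{cl-deform}, $r$ is birational, the pull-backs of $\alpha$ and $h$ to $Z$ are ample, and $(r^*\alpha)^n=v$. Restricting \eqref{e-fixed} to $W_{s_i}$, pulling it back and adding $K_{W/W_{s_i}}$, we obtain
\begin{equation}\label{e-fixed2}
K_W+p^*\psi_i^*D(x_l)\sim r^*h_l+F_l',\qquad F_l'\geq K_{W/Y_i}.
\end{equation}
By Claim \ref{cl-deform} the divisors $F_l'$ are $r$-exceptional. In particular every $p$-exceptional divisor is $r$-exceptional.

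The difference $p^*\psi_i^*A-q^*A$ is $p$-exceptional. So \eqref{e-combination} and \eqref{e-fixed2} give
\[
r^*\alpha\equiv q^*A+B
\]
for an $r$-exceptional $\R$-divisor $B$. Since $-B$ is $r$-nef, the negativity lemma shows that $B\geq0$. Now
\[
0=v-v=(r^*\alpha)^n-(q^*A)^n=\sum_{j=0}^{n-1}B\cdot(r^*\alpha)^j\cdot(q^*A)^{n-1-j},
\]
and each term of the sum is non-negative. Hence $B\cdot(r^*\alpha+q^*A)^{n-1}=0$.

Let $\Gamma$ be the normalization of the image of $W$ in $X_i\times Z$. The class $r^*\alpha+q^*A$ is the pull-back of an ample class on $\Gamma$, so $B$ is exceptional over $\Gamma$. It is also numerically trivial over $\Gamma$, and the negativity lemma gives $B=0$. Thus $q$ and $r$ contract the same curves, and they identify $X_i$ with $Z$. Pushing \eqref{e-fixed2} forward and summing over $l$, we see that $kK_{X_i}+D(x_1+\dots+x_k)$ is the pull-back of $h$ to $Z$, which is ample.
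\end{proof}

The class $kK+x_1+\dots+x_k\in\Lambda$ is as required.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{t-main}]
There is a finite subset of $\Lambda$ which contains an ample class of every $X\in\Fam$. Otherwise we could enumerate $\Lambda$ and choose $X_i\in\Fam$ on which none of the first $i$ elements is ample, contradicting Theorem \ref{t-sequence}. The Hilbert polynomials of these finitely many classes are determined by $P$. So $\Fam$ is bounded by Matsusaka's theorem \cite{Mat72}.

The degrees of the divisors $D_j$ with respect to these classes are also determined by $P$. Hence the tuples $(X,D_1,\dots,D_\rho)$ occur in a smooth projective family with relative Cartier divisors, over a scheme $R$ of finite type. Let $\sigma\subset\R^\rho$ be a simplex with rational vertices which contains $a$ in its interior. The set $R_\sigma$ of points over which $D(x)$ is ample for every vertex $x$ of $\sigma$ is open. Each member of $\Fam$ lies over some $R_\sigma$. Since $R$ is Noetherian, finitely many of these open sets cover their union. The intersection of the corresponding simplices is a neighborhood of $a$ which is ample on every $X\in\Fam$.
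\end{proof}

\begin{proof}[Proof of Corollary \ref{c-main}]
No rational curve passes through a very general point of a non-uniruled variety, so Theorem \ref{t-main} applies with any $\ve$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-symp}]
Let $X=(M,J)$. Since $h^{2,0}(X)=0$, the manifold $X$ is projective, its group of line bundles modulo numerical equivalence is $\Lambda=H^2(M,\Z)/\mathrm{torsion}$, and its K\"ahler cone is its ample cone. The Chern classes of $X$ are those of $(M,\omega)$. By Riemann--Roch, all these varieties therefore have the same numerical type $(\Lambda,P,a)$, where $a=[\omega]$.

It remains to check the condition on rational curves. Fix one almost complex structure $J_0$ compatible with $\omega$. There is $\hbar>0$ such that every non-constant $J_0$-holomorphic sphere has area at least $\hbar$ \cite[Proposition 4.1.4]{MS12}. Suppose that $X$ is uniruled. Choose a very ample divisor $H$ on $X$ and $\lambda>0$ such that $\lambda H-a$ and $2a-\lambda H$ are ample. Let $C$ have the least $H$-degree among the rational curves through a very general point $z\in X$. By Theorem \ref{t-gw} and the symplectic invariance of Gromov--Witten invariants, $[C]$ is represented by a $J_0$-holomorphic stable map of genus zero. Hence $a\cdot C\geq\hbar$. For any rational curve $C'$ through $z$ we get
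\[
2a\cdot C'\geq\lambda H\cdot C'\geq\lambda H\cdot C\geq a\cdot C\geq\hbar.
\]
So Theorem \ref{t-main} applies with $\ve=\hbar/2$. Finally, the smooth members of a bounded family belong to finitely many deformation types.
\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. D. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BFJ09]{BFJ09} S. Boucksom, C. Favre and M. Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. \textbf{18} (2009).

\bibitem[Bir23]{Bir23} C. Birkar, \emph{Geometry of polarised varieties}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{137} (2023).

\bibitem[Che21]{Che21} G. Chen, \emph{The J-equation and the supercritical deformed Hermitian--Yang--Mills equation}, Invent. Math. \textbf{225} (2021).

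\bibitem[DEL00]{DEL00} J.-P. Demailly, L. Ein and R. Lazarsfeld, \emph{A subadditivity property of multiplier ideals}, Michigan Math. J. \textbf{48} (2000).

\bibitem[Dem96]{Dem96} J.-P. Demailly, \emph{Effective bounds for very ample line bundles}, Invent. Math. \textbf{124} (1996).

\bibitem[DP21]{DP21} V. V. Datar and V. P. Pingali, \emph{A numerical criterion for generalised Monge--Amp\`ere equations on projective manifolds}, Geom. Funct. Anal. \textbf{31} (2021).

\bibitem[FKL16]{FKL16} M. Fulger, J. Koll\'ar and B. Lehmann, \emph{Volume and Hilbert function of $\R$-divisors}, Michigan Math. J. \textbf{65} (2016).

\bibitem[FM24]{FM24} H. Fang and B. Ma, \emph{On a fully nonlinear elliptic equation with differential forms}, Adv. Math. \textbf{454} (2024).

\bibitem[FMP09]{FMP09} A. Figalli, F. Maggi and A. Pratelli, \emph{A refined Brunn--Minkowski inequality for convex sets}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009).

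\bibitem[FrM94]{FrM94} R. Friedman and J. W. Morgan, \emph{Smooth four-manifolds and complex surfaces}, Springer, 1994.

\bibitem[Fuj84]{Fuj84} A. Fujiki, \emph{Coarse moduli space for polarized compact K\"ahler manifolds}, Publ. Res. Inst. Math. Sci. \textbf{20} (1984).

\bibitem[HL10]{HL10} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem[Huy03]{Huy03} D. Huybrechts, \emph{Finiteness results for compact hyperk\"ahler manifolds}, J. Reine Angew. Math. \textbf{558} (2003).

\bibitem[Jia25]{Jia25} J. Jiao, \emph{The volume function is upper semicontinuous on families of divisors}, preprint, 2025.

\bibitem[KM83]{KM83} J. Koll\'ar and T. Matsusaka, \emph{Riemann--Roch type inequalities}, Amer. J. Math. \textbf{105} (1983).

\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

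\bibitem[Kol98]{Kol98} J. Koll\'ar, \emph{Low degree polynomial equations: arithmetic, geometry and topology}, European Congress of Mathematics, Vol. I (Budapest, 1996), Birkh\"auser, 1998.

\bibitem[Kol23]{Kol23} J. Koll\'ar, \emph{Families of varieties of general type}, Cambridge University Press, 2023.

\bibitem[Lan04]{Lan04} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. (2) \textbf{159} (2004).

\bibitem[Laz04]{Laz04} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[Mat72]{Mat72} T. Matsusaka, \emph{Polarized varieties with a given Hilbert polynomial}, Amer. J. Math. \textbf{94} (1972).

\bibitem[Miy87]{Miy87} Y. Miyaoka, \emph{Deformations of a morphism along a foliation and applications}, Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math. \textbf{46}, Amer. Math. Soc., 1987.

\bibitem[MS12]{MS12} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

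\bibitem[OT87]{OT87} T. Ohsawa and K. Takegoshi, \emph{On the extension of $L^2$ holomorphic functions}, Math. Z. \textbf{195} (1987).

\bibitem[Pop16]{Pop16} D. Popovici, \emph{Sufficient bigness criterion for differences of two nef classes}, Math. Ann. \textbf{364} (2016).

\bibitem[Rua99]{Rua99} Y. Ruan, \emph{Virtual neighborhoods and pseudo-holomorphic curves}, Turkish J. Math. \textbf{23} (1999).

\bibitem[SB92]{SB92} N. I. Shepherd-Barron, \emph{Miyaoka's theorems on the generic seminegativity of $T_X$ and on the Kodaira dimension of minimal regular threefolds}, Flips and abundance for algebraic threefolds, Ast\'erisque \textbf{211} (1992).

\bibitem[Sch84]{Sch84} G. Schumacher, \emph{Moduli of polarized K\"ahler manifolds}, Math. Ann. \textbf{269} (1984).

\bibitem[Siu93]{Siu93} Y.-T. Siu, \emph{An effective Matsusaka big theorem}, Ann. Inst. Fourier \textbf{43} (1993).

\bibitem[Siu02]{Siu02} Y.-T. Siu, \emph{Extension of twisted pluricanonical sections with plurisubharmonic weight and invariance of semipositively twisted plurigenera for manifolds not necessarily of general type}, Complex geometry (G\"ottingen, 2000), Springer, 2002.

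\bibitem[ST16]{ST16} S. Schreieder and L. Tasin, \emph{Algebraic structures with unbounded Chern numbers}, J. Topol. \textbf{9} (2016).

\bibitem[Tom10]{Tom10} M. Toma, \emph{A note on the cone of mobile curves}, C. R. Math. Acad. Sci. Paris \textbf{348} (2010).

\bibitem[WN19]{WN19} D. Witt Nystr\"om, \emph{Duality between the pseudoeffective and the movable cone on a projective manifold}, with an appendix by S. Boucksom, J. Amer. Math. Soc. \textbf{32} (2019).

\end{thebibliography}

\end{document}
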